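\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\title[Almost Periodic Ignition Nonlinearities]{Asymptotic Behavior of a Reaction-Diffusion Equation with an Almost Periodic Ignition Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ignition nonlinearity, almost periodic media, front speeds, homogenization}
\begin{document}
\begin{abstract}
We study the reaction-diffusion equation of combustion in an almost periodic medium. In dimensions $n\le3$ we prove that a front speed exists in every direction and that the large scale motion of the burned region is governed by a Hamilton-Jacobi equation. In every dimension $n\ge4$ we show that this can fail under the same hypotheses, even for a uniform limit of periodic media. The failure is exceptional: in any dimension, homogenization holds for all but countably many members of a strictly increasing family of nonlinearities.
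\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the behavior, over long times and large distances, of solutions of
\begin{equation}\label{eq}
u_t-\Delta u-f(x,u)=0\quad\text{in }\R^n\times(0,\infty),
\end{equation}
where $f\ge0$ is almost periodic in $x$ and of ignition type in $u$, so that it vanishes at low temperatures. A model case is $f=a(x)(u-b(x))_+(1-u)_+$. The hyperbolic scaling $u^\epsilon(x,t):=u(x/\epsilon,t/\epsilon)$ leads to
\begin{equation}\label{eqeps}
u^\epsilon_t-\epsilon\Delta u^\epsilon-\frac1\epsilon f\Big(\frac x\epsilon,u^\epsilon\Big)=0\ \text{ in }\R^n\times(0,\infty),\qquad u^\epsilon(\cdot,0)=u_0^\epsilon .
\end{equation}
If the data concentrate on a closed set $G_0$, one expects $u^\epsilon(x,t)$ to tend to $0$ for $t<\tau(x)$ and to $1$ for $t>\tau(x)$, where the arrival time $\tau$ solves
\begin{equation}\label{eff}
\overline H(D\tau)=1\ \text{ in }\R^n\setminus G_0,\qquad \tau=0\ \text{ on }G_0 .
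\end{equation}
Here $\overline H(p)=|p|\,c(p/|p|)$, and $c(e)$ is the speed of a front with normal $e$. We determine the dimensions in which this is true. It always holds for $n\le3$ (Theorem \ref{main1}). In every dimension it holds apart from countably many values of a parameter such as the ignition temperature (Theorem \ref{main2}). For each $n\ge4$ there are exceptions (Theorem \ref{main3}).

For KPP nonlinearities the speed is determined by the linearization at $u=0$. This underlies the work of G\"artner and Freidlin \cite{GF}, of Evans and Souganidis \cite{ES}, and, in almost periodic media, of Berestycki and Nadin \cite{BN} and Zhang \cite{Zhang}. For an ignition nonlinearity the linearization is the heat equation, and it carries no information about the speed. In periodic media its place is taken by the pulsating fronts of Xin \cite{Xin} and Berestycki and Hamel \cite{BH}. Spreading shapes for periodic media were found by Weinberger \cite{W} and Rossi \cite{R}, homogenization was proved in all dimensions by Lin and Zlato\v s \cite{LZ}, and unbounded initial supports were recently studied by Guo, Hamel, and Rossi \cite{GHR}.

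Without periodicity, speeds exist almost surely in one-dimensional stationary ergodic media, by Nolen and Ryzhik \cite{NR} and Zlato\v s \cite{Z13}. In several dimensions, Zlato\v s \cite{Z17} proved that transition zones have bounded width for $n\le3$ and need not for $n\ge4$. Building on this, Lin and Zlato\v s \cite{LZ} obtained a spreading shape for almost every realization of a stationary ergodic medium with $n\le3$. They deduced homogenization when this shape has no corners, but corners occur even in periodic media. Zhang and Zlato\v s \cite{ZZ} removed that condition for media with finite range of dependence and for certain limits of them, and they left open whether the restriction $n\le3$ is needed. An almost periodic medium does not decorrelate, so their theorems do not apply to it. To our knowledge, the existence of front speeds in all directions in this setting was open for every $n\ge2$.

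Our method comes from the construction of approximate correctors for a nonlocal KPP equation by Zhang \cite{Zhang}, which develops the almost periodic homogenization of Ishii \cite{I}. In \cite{Zhang} no limiting equation is available. Instead, comparison shows that the discounted solutions are almost periodic uniformly in the discount, and a direct estimate of the nonlocal term then rules out their oscillation. We apply this two-step scheme to the nonlinear equation, with the elapsed time in place of the inverse discount. Comparison copies one hot point to a relatively dense set, uniformly in time, and a direct estimate shows that such a set burns a whole half-space after a bounded delay. The new difficulty is that the copying forces us to enlarge $f$ slightly, and whether this enlargement is harmless depends on the dimension.

Several other ingredients are borrowed. For $n\le3$ we use the lower bound on $u_t$ from \cite{Z17}, through a dilation of time as in \cite{ZZ}. The passage from front speeds to \eqref{eff} follows the approach of Barles and Souganidis \cite{BS} and of \cite{LZ}, where the role of a small ambient temperature was identified. Our counterexample builds on the observation in \cite{Z17} that for $n\ge4$ a hot line need not ignite its surroundings.

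Section \ref{sec:ass} lists the assumptions, and Section \ref{sec:main} contains the results and an informal explanation of them. We construct the front speeds in Section \ref{sec:hom} and deduce the convergence of $u^\epsilon$ in Section \ref{sec:conv}. Section \ref{sec:fail} is devoted to the counterexample.

\section{Assumptions}\label{sec:ass}
The function $f:\R^n\times\R\to[0,\infty)$ is Lipschitz with constant $K\ge1$, and for some $\theta\in(0,\frac13]$,
\begin{equation}\label{A1}
f(x,u)=0\ \text{ for }u\notin(\theta,1),\qquad f(x,\cdot)\text{ is nonincreasing on }[1-\theta,1].
\end{equation}
There are $\theta_0\in[\theta,1)$ and a Lipschitz function $f_0$, positive on $(\theta_0,1)$ and zero elsewhere, with
\begin{equation}\label{A2}
f(x,u)\ge f_0(u).
\end{equation}
Almost periodicity means that
\begin{equation}\label{A3}
\{f(\cdot+z,\cdot):z\in\R^n\}\text{ is relatively compact for uniform convergence.}
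\end{equation}
We call $\xi$ a \emph{$\delta$-almost period} if $\|f(\cdot+\xi,\cdot)-f\|_\infty\le\delta$. By \eqref{A3}, for each $\delta>0$ there is $R$ such that every ball of radius $R$ contains a $\delta$-almost period.

In Theorems \ref{main1} and \ref{main3} we also ask that a reaction, once started, does not switch off:
\begin{equation}\label{A4}
\text{for each $\zeta>0$ there is $\eta>0$ such that }\ f(x,u)\ge\zeta,\ u\le u'\le\theta_0\ \Longrightarrow\ f(x,u')\ge\eta .
\end{equation}
Without a condition of this kind, even homogeneous nonlinearities produce terraces of fronts with different speeds \cite{Z17}. The model case satisfies \eqref{A1}--\eqref{A4} if $a,b$ are Lipschitz and almost periodic, $\inf a>0$, and $0<\inf b\le\sup b<1$.

Solutions always take values in $[0,1]$. By Aronson and Weinberger \cite{AW} and comparison, there are $c_0>0$ and, for each $\alpha\in(\theta_0,1)$, a radius $R_\alpha$ such that solutions of \eqref{eq} satisfy
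\begin{equation}\label{spread}
u(\cdot,0)\ge\alpha\text{ on }B(z,R_\alpha)\quad\Longrightarrow\quad\lim_{t\to\infty}\ \inf_{|x-z|\le c_0t}u(x,t)=1,
\end{equation}
at a rate that depends only on $n,f_0,\alpha$. Concerning the initial data, $G_0\ne\emptyset$ is closed, $0\le u_0^\epsilon\le1$, and for some $\alpha\in(\theta_0,1)$,
\begin{equation}\label{data}
\left\{\begin{array}{l}
u_0^\epsilon\to0\text{ locally uniformly in }\R^n\setminus G_0,\\
\text{each $x\in G_0$ is a limit of points $x_\epsilon$ with $u_0^\epsilon\ge\alpha$ on $B(x_\epsilon,\epsilon R_\alpha)$.}
\end{array}\right.
\end{equation}
This covers $u_0^\epsilon=\alpha\one_O$ for any nonempty open set $O$, with $G_0=\overline O$. It also covers the rescalings of a fixed compactly supported datum that is at least $\alpha$ on a ball of radius $R_\alpha$, with $G_0=\{0\}$.

Finally, let $\theta_f\in[\theta,\theta_0]$ be the largest number such that $f(\cdot,u)\equiv0$ for $u\le\theta_f$. If $f$ and $f'$ both satisfy \eqref{A1}--\eqref{A3}, possibly with different constants, we write $f\prec f'$ when
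\begin{equation}\label{order}
f'(x,u)\ge f(x,u)+g(u)\quad\text{for a continuous $g\ge0$ that is positive on }[\theta_f,1).
\end{equation}

\section{Main Results, Heuristic Derivation}\label{sec:main}
\begin{defn}
We say that $f$ \emph{homogenizes} if there is a Lipschitz function $c:S^{n-1}\to(0,\infty)$ with the following property. For all $G_0$ and $u_0^\epsilon$ satisfying \eqref{data}, the solutions of \eqref{eqeps} converge locally uniformly to $0$ in $\{0\le t<\tau(x)\}$ and to $1$ in $\{t>\tau(x)\}$, where $\tau$ is the unique continuous nonnegative viscosity solution of \eqref{eff}.
\end{defn}

\begin{theorem}\label{main1}
If $n\le3$ and \eqref{A1}--\eqref{A4} hold, then $f$ homogenizes.
\end{theorem}

\begin{theorem}\label{main2}
Let $n\ge1$, and let $(f_s)$, with $s$ in an interval, satisfy \eqref{A1}--\eqref{A3} with a common Lipschitz constant $K$. If $f_s\prec f_{s'}$ whenever $s<s'$, then $f_s$ homogenizes for all but countably many $s$.
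\end{theorem}

\begin{theorem}\label{main3}
Let $n\ge4$. There are a nonlinearity $f$ satisfying \eqref{A1}--\eqref{A4}, a compact set $Q\subset\R^n$ with nonempty interior, and sequences $t_k,t_k'\to\infty$ with the following property. Every solution of \eqref{eq} with $u(\cdot,0)\le\one_{\{x_1\le0\}}$ that tends to $1$ locally uniformly as $t\to\infty$ satisfies
$$\lim_{k\to\infty}\min_{x\in Q}u(t_kx,t_k)=1,\qquad\limsup_{k\to\infty}\max_{x\in Q}u(t_k'x,t_k')\le\frac14 .$$
In particular, $f$ does not homogenize. Moreover, $f$ is a uniform limit of periodic nonlinearities.
\end{theorem}

By Theorem \ref{main2}, in every dimension $a(x)(u-b)_+(1-u)_+$ homogenizes for all but countably many constants $b\in(0,1)$. The theorem also applies to
\begin{equation}\label{fs}
f^s(x,u):=f(x,u)+s\,(u-\theta_f+s)_+(1-u)_+,\qquad0<s<\theta_f,
\end{equation}
so any $f$ satisfying \eqref{A1}--\eqref{A3} is a uniform limit of nonlinearities that homogenize.

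\begin{remark}
For $G_0=\{0\}$ we have $\tau(x)=\max_{|e|=1}x\cdot e/c(e)$. Indeed, this function is a maximum of solutions, and any of its subgradients $p$ at $x\ne0$ satisfies $\tau(x)=p\cdot x\le\overline H(p)\tau(x)$. Thus Theorems \ref{main1} and \ref{main2} contain the Freidlin-G\"artner formula: compactly supported data as in Section \ref{sec:ass} spread with the shape $\bigcap_e\{x\cdot e<c(e)\}$. Theorem \ref{main3} shows that for $n\ge4$ there may be neither a spreading shape nor a front speed. It concerns one medium. We do not decide whether failure can occur for quasi-periodic media, or for almost every element of a hull.
\end{remark}

The following discussion is informal and is not used in the proofs. Suppose that a solution started from a half-space with normal $e$ reaches the ignition temperature somewhere at distance $\ell$ by time $T$. Translating by almost periods, we find that a slightly stronger nonlinearity $f'$ does the same on a relatively dense set of points, whichever half-space with normal $e$ we start from. These points together ignite everything up to distance $\ell-O(1)$ by time $T+O(1)$. Hence the fastest point of the front for $f$ is no faster than the slowest point of the front for $f'$. A single speed therefore exists unless the speed jumps when $f$ is increased, and a monotone function has only countably many jumps.

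A jump requires that a very small increase of $f$ can save a very long time, so the solution must be able to stall. The model for stalling is a half-line of hot spots ending at a spot that has not yet ignited. The temperature there tends to a multiple of $\sum_{m\ge1}m^{2-n}$. For $n\le3$ the sum diverges, and the next spot always ignites. For $n\ge4$ the sum is finite, and an arbitrarily small change of one ignition temperature decides whether the line advances.

\section{Proof of Homogenization}\label{sec:hom}
Given a unit vector $e$, a point $z$, and $\alpha\in(\theta_0,1)$, $\delta\in(0,\theta)$, let $U^\alpha_z$ and $V^\delta_z$ be the solutions of \eqref{eq} with
$$U^\alpha_z(x,0)=\alpha\one_{\{(x-z)\cdot e\le0\}},\qquad V^\delta_z(x,0)=\delta+(1-\delta)\one_{\{(x-z)\cdot e\le0\}} .$$
The goal of this section is to show that they move with the same speed, uniformly in $z$.

\begin{theorem}\label{speeds}
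Let $f$ be as in Theorem \ref{main1}, or let $f=f_s$ be as in Theorem \ref{main2} with $s$ outside a countable set. There is a Lipschitz function $c_f:S^{n-1}\to(0,\infty)$ such that for every $e$,
\begin{align}
\lim_{t\to\infty}\inf\{U^\alpha_z(x,t):z\in\R^n,\ (x-z)\cdot e\le ct\}&=1&&\text{if }c<c_f(e),\ \alpha\in(\theta_0,1),\label{low}\\
\limsup_{t\to\infty}\,\sup\{V^\delta_z(x,t):z\in\R^n,\ (x-z)\cdot e\ge ct\}&\le\delta&&\text{if $c>c_f(e)$ and $\delta$ is small enough.}\label{up}
\end{align}
\end{theorem}

Until the proof of the theorem we assume only \eqref{A1}--\eqref{A3}. We begin with two elementary estimates. Set $M:=\sqrt n\,(K+2)$.

\begin{lemma}\label{local}
If $u,\tilde u$ solve \eqref{eq} and $u(\cdot,0)\le\tilde u(\cdot,0)$ on $B(x,MT)$, then $u(x,t)\le\tilde u(x,t)+2n\exp(-T)$ for $0\le t\le T$.
\end{lemma}
\begin{proof}
The function $(u-\tilde u)_+$ is a subsolution of $w_t=\Delta w+Kw$. At $t=0$ it lies below the solution $w(y,t)=2\exp((K+1)t-(K+2)T)\sum_i\cosh(y_i-x_i)$.
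\end{proof}

The second estimate says that a relatively dense set of persistent heat sources raises the temperature everywhere in bounded time.

\begin{lemma}\label{collective}
Given $r,R,\gamma>0$ and $0<\alpha<\alpha'\le1$, there are $\rho,T_*>0$ with the following property. Let $E$ be open, and suppose that each point of $B(y,\rho)$ is within distance $R$ of the center of a ball of radius $r$ contained in $E$. If $u\ge0$ and
$$u_t-\Delta u\ge\gamma\one_E(x)(\alpha'-u)_+\quad\text{in }B(y,\rho)\times(0,T_*],$$
then $u(y,T_*)\ge\alpha$.
\end{lemma}
\begin{proof}
The function $w=\alpha'-u\le1$ satisfies $w_t-\Delta w+\gamma\one_Ew\le0$. A Brownian motion with generator $\Delta$, started anywhere in $B(y,\rho)$, stays in $E$ during $[\frac12,1]$ with probability at least some $b=b(n,r,R)>0$. For integer $T_*$, the Feynman-Kac formula and the Markov property give
$$w(y,T_*)\le\big(1-b(1-\exp(-\gamma/2))\big)^{T_*}+\mathbb P\big(\text{the motion from $y$ leaves $B(y,\rho)$ by time }T_*\big).$$
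Choose $T_*$ and then $\rho$ so that the right side is at most $\alpha'-\alpha$.
\end{proof}

We define $c_f(e)$ to be the supremum of the numbers $c$ for which the limit in \eqref{low} equals $1$. By \eqref{spread}, for all $\alpha,\alpha'\in(\theta_0,1)$ there is $s_0>0$ such that every solution satisfies
\begin{equation}\label{wait}
u(\cdot,t)\ge\alpha'\text{ on a half-space}\quad\Longrightarrow\quad u(\cdot,t')\ge\alpha\text{ on that half-space for all }t'\ge t+s_0 .
\end{equation}
Hence $c_f(e)$ does not depend on $\alpha$, and by comparison it is nondecreasing in $f$. We have $c_0\le c_f\le K+1$, by \eqref{spread} and the supersolution $\exp((K+1)t-(x-z)\cdot e)$.

\begin{lemma}\label{restart}
\emph{(i)} Let $s_0$ be as in \eqref{wait}. If $U_z^\alpha(x,T)\ge\alpha'$ for all $z$ and all $x$ with $(x-z)\cdot e\le\ell$, then $\ell\le c_f(e)(T+s_0)$.

\emph{(ii)} $|c_f(e)-c_f(e')|\le M|e-e'|$ for all unit vectors $e,e'$.
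\end{lemma}
\begin{proof}
For (i) we may assume $\ell>0$. By \eqref{wait}, $U^\alpha_z(\cdot,T+s_0)\ge U^\alpha_{z+\ell e}(\cdot,0)$. Iterating, we get $U^\alpha_z(x,k(T+s_0))\ge\alpha$ for $(x-z)\cdot e\le k\ell$. By \eqref{wait} again, $U^\alpha_z$ exceeds any given number less than $1$ on this half-space after a further delay independent of $k$ and $z$. So the limit in \eqref{low} equals $1$ for every $c<\ell/(T+s_0)$.

For (ii), let $c<c_f(e)$ and $c':=c-M|e-e'|$. Suppose that $(x-z')\cdot e'\le c'T$, and put $z:=x-cTe$. If $y\in B(x,MT)$ and $(y-z)\cdot e\le0$, then
$$(y-z')\cdot e'\le(y-x)\cdot e+MT|e-e'|+c'T\le0 .$$
By Lemma \ref{local}, the solution started from $\alpha\one_{\{(y-z')\cdot e'\le0\}}$ is at least $U_z^\alpha(x,T)-2n\exp(-T)$ at $(x,T)$. For large $T$ this is at least $\alpha$, uniformly in $x$ and $z'$. Part (i) with $T\to\infty$ gives $c'\le c_f(e')$, and (ii) follows by symmetry.
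\end{proof}

We will need solutions that increase in time. For $\alpha\in(\theta_0,1)$, let $\psi=\alpha$ on $(-\infty,0]$, let $\psi$ solve $\psi''+f_0(\psi)=0$ with $\psi'(0)=0$ up to its first zero $\ell_\alpha$, and let $\psi=0$ afterwards. Then $\psi''+f_0(\psi)\ge0$ in the sense of distributions. So the solution $\Psi^\alpha_z$ of \eqref{eq} with datum $\psi((x-z)\cdot e)$ satisfies
\begin{equation}\label{Psi}
(\Psi^\alpha_z)_t\ge0,\qquad U^\alpha_z\le\Psi^\alpha_z\le U^\alpha_{z+\ell_\alpha e}.
\end{equation}

The next proposition is the central step, and it is the counterpart of the construction of approximate correctors in \cite{Zhang}. It holds in every dimension.

\begin{proposition}\label{key}
Let $f\prec f'$ and $c':=c_{f'}(e)$. For every sufficiently small $\delta>0$ there is $C>0$ such that the solutions $V_z^\delta$ for the nonlinearity $f$ satisfy
\begin{equation}\label{keybound}
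V^\delta_z(x,t)\le\delta+\exp\big(-c'((x-z)\cdot e-c't-C)\big)\quad\text{for all }z,x\in\R^n,\ t\ge0 .
\end{equation}
\end{proposition}
\begin{proof}
Let $g$ be as in \eqref{order}. Take $\delta<\theta$ so small that $\alpha:=1-\delta>\theta_0$, that $g>0$ on $[\theta_f-2\delta,1)$, and that $g\ge2K\delta$ on $[\theta_f-\delta,1-\theta]$. Let $\mathcal Z$ be the set of $\delta'$-almost periods of $f$, where $\delta':=\frac12\min_{[\theta_f-\delta,1-\delta]}g$, and choose $R$ so that $\mathcal Z$ meets every ball of radius $R$. We claim that
\begin{equation}\label{translate}
f(y+\xi,u+\delta)\le f'(y,u)\quad\text{for all }y\in\R^n,\ u\in\R,\ \xi\in\mathcal Z.
\end{equation}
The left side vanishes unless $u\in[\theta_f-\delta,1-\delta]$. In that range $f(y,u+\delta)\le f(y,u)+g(u)/2$, by the Lipschitz bound if $u\le1-\theta$ and by monotonicity otherwise. The translation adds at most $\delta'\le g(u)/2$, which proves the claim.

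Now suppose that $V^\delta_z(x,T)\ge\theta_f$, and put $\ell:=(x-z)\cdot e$. We will show that
\begin{equation}\label{edge}
\ell\le c'T+C
\end{equation}
with $C$ independent of $z,x,T$. Let $z'$ be arbitrary, and let $\Psi:=\Psi^\alpha_{z'}$ be the solution in \eqref{Psi} for the nonlinearity $f'$.

We first copy the hot point. If $\xi\in\mathcal Z$ and $(z-\xi-z')\cdot e\le0$, then $V_z^\delta(\cdot+\xi,0)\le\Psi(\cdot,0)+\delta$. By \eqref{translate} and comparison this inequality persists for all times. Since $\Psi$ is nondecreasing in time,
\begin{equation}\label{hot}
\Psi(x-\xi,t)\ge\theta_f-\delta\quad\text{for all }t\ge T.
\end{equation}
Given $y$ with $(y-z')\cdot e\le\ell-R$, choose $\xi\in\mathcal Z$ with $|x-\xi-y|\le R$. Then
$$(z-\xi-z')\cdot e=(x-\xi-y)\cdot e+(y-z')\cdot e-\ell\le0 .$$
So every such $y$ is within distance $R$ of a point $x-\xi$ for which \eqref{hot} holds.

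Next we let these points ignite the half-space. Parabolic estimates bound $|D\Psi|$ for $t\ge1$ by a constant depending only on $n$ and $f'$. Hence there is $r>0$, independent of $z,z',x,T$, such that $\Psi\ge\theta_f-2\delta$ for $t\ge T+1$ on the union $E$ of the balls of radius $r$ around the points in \eqref{hot}. With $\gamma:=\min_{[\theta_f-2\delta,1-\delta/2]}g>0$, we obtain
$$\Psi_t-\Delta\Psi\ge g(\Psi)\ge\gamma\one_E\,(1-\delta/2-\Psi)_+\quad\text{for }t\ge T+1 .$$
Lemma \ref{collective} gives $\Psi(y,T+1+T_*)\ge\alpha$ whenever $(y-z')\cdot e\le\ell-R-\rho$. As $z'$ is arbitrary, \eqref{Psi} and Lemma \ref{restart}(i), applied to $f'$, yield
$$\ell-R-\rho-\ell_\alpha\le c'(T+1+T_*+s_0).$$
This is \eqref{edge}. It shows that $V^\delta_z<\theta_f$ in the region $\{(x-z)\cdot e>c't+C\}$, so $V_z^\delta$ solves the heat equation there. The right side of \eqref{keybound} also solves the heat equation. It is at least $1$ outside the region and at least $\delta$ at $t=0$, so the maximum principle concludes the proof.
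\end{proof}

To remove the enlargement of $f$ when $n\le3$, we use the following result of Zlato\v s.

\begin{proposition}[{\cite[Theorem 2.4(i)]{Z17}}]\label{zl}
Let $n\le3$, and assume \eqref{A1}, \eqref{A2}, and \eqref{A4}. Let $u$ solve \eqref{eq} with $\alpha\one_{\{x\cdot e\le0\}}\le u(\cdot,0)\le\one_{\{x\cdot e\le\ell\}}$ for some $\alpha>\theta_0$ and $\ell\ge0$. Then for each $\kappa\in(0,\frac12)$ there are $\mu_\kappa,T_\kappa>0$ such that $u_t(x,t)\ge\mu_\kappa$ whenever $t\ge T_\kappa$ and $\kappa\le u(x,t)\le1-\kappa$.
\end{proposition}

The hypothesis in \cite{Z17} is that, for a sufficiently small $\zeta>0$, the reaction stays bounded below up to $u=\theta_0$ once it has exceeded $\zeta u$. This follows from \eqref{A4}, because $f(x,u)>\zeta u$ forces $f(x,u)>\zeta\theta$.

\begin{proof}[Proof of Theorem \ref{speeds}]
The function $c_f$ is positive and Lipschitz, and \eqref{low} holds by its definition. By Proposition \ref{key}, \eqref{up} follows once we know that
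\begin{equation}\label{regular}
c_f(e)=\inf_{f\prec f'}c_{f'}(e)\quad\text{for every }e .
\end{equation}

Consider first a family as in Theorem \ref{main2}. For each $e$, the function $s\mapsto c_{f_s}(e)$ is nondecreasing. Discard the right endpoint of the interval, and discard the discontinuity points of these functions for $e$ in a countable dense set. This removes countably many $s$. By Lemma \ref{restart}(ii), the functions $c_{f_s}$ have a common Lipschitz constant, so at every remaining $s$ we have continuity in $s$ for all $e$. This gives \eqref{regular}.

Now let $f$ be as in Theorem \ref{main1}, and fix $e$ and $\lambda\in(0,1)$. Fix also $\alpha\in(\theta_0,1)$, and apply Proposition \ref{zl} to the single solution $\Psi:=\Psi^\alpha_0$. Choose successively $\kappa\in(0,\theta/4)$, $\kappa'\in(0,\kappa)$, and $s\in(0,\theta/4)$ so that
$$1-3\kappa>\theta_0,\qquad2K\kappa\le\lambda\mu_{\theta/4},\qquad K\kappa'\le\min_{[1-2\kappa,1-\kappa]}f_0,\qquad s\le\min\{K\kappa,\lambda\mu_{\kappa'}\}.$$
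Put $T:=\max\{T_{\theta/4},T_{\kappa'}\}$ and
$$\Psi^\pm(x,t):=\Psi(x,(1\pm\lambda)t+T)\pm\kappa .$$
We claim that $\Psi^+$ is a supersolution for the nonlinearity $f^s$ of \eqref{fs}, and that $\Psi^-$ is a subsolution for $f(\cdot+\xi,\cdot)$ whenever $\xi$ is an $s$-almost period. This amounts to
$$f^s(x,\Psi+\kappa)\le f(x,\Psi)+\lambda\Psi_t,\qquad f(x+\xi,\Psi-\kappa)\ge f(x,\Psi)-\lambda\Psi_t$$
at times $t\ge T$. Recall that $\Psi_t\ge0$ and $f^s\le f+s$. There are four cases.
\begin{itemize}
\item If $\Psi\le\theta/4$, then $f^s(x,\Psi+\kappa)=f(x,\Psi)=0$.
\item If $\theta/4\le\Psi\le1-\theta/4$, then $\lambda\Psi_t\ge K\kappa+s$, and we use the Lipschitz bound.
\item If $1-\theta/4\le\Psi\le1-\kappa'$, then $\lambda\Psi_t\ge s$, and we use the monotonicity in \eqref{A1}.
\item If $\Psi\ge1-\kappa'$, then $f^s(x,\Psi+\kappa)=0$ and $f(x,\Psi)\le K\kappa'\le f_0(\Psi-\kappa)$.
\end{itemize}
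Both inequalities hold in each case, which proves the claim.

Let $0<c<c_{f^s}(e)$. Since $\Psi^+(\cdot,0)\ge\alpha\one_{\{x\cdot e\le0\}}$, comparison gives $\Psi^+(x,t)\ge1-\kappa$ for $x\cdot e\le ct$ and large $t$. Equivalently,
$$\Psi^-\Big(x,\frac{1+\lambda}{1-\lambda}t\Big)\ge1-3\kappa\quad\text{for $x\cdot e\le ct$ and large }t.$$
Because $\Psi(x,T)\le\exp((K+1)T+\ell_\alpha-x\cdot e)$, there is $C$ with $\Psi^-(\cdot,0)\le(1-\kappa)\one_{\{x\cdot e\le C\}}$. There is also $R$ such that every $z$ admits an $s$-almost period $\xi$ with $C\le(z-\xi)\cdot e\le C+2R$. For this $\xi$, comparison gives $U_z^{1-\kappa}(\cdot+\xi,\cdot)\ge\Psi^-$. Therefore, for large $t$ and all $z$,
$$U_z^{1-\kappa}\Big(y,\frac{1+\lambda}{1-\lambda}t\Big)\ge1-3\kappa\quad\text{whenever }(y-z)\cdot e\le ct-C-2R .$$
Lemma \ref{restart}(i) with $t\to\infty$ yields $c_f(e)\ge\frac{1-\lambda}{1+\lambda}c$, and hence $c_f(e)\ge\frac{1-\lambda}{1+\lambda}c_{f^s}(e)$. Since $f\prec f^s$ and $\lambda$ is arbitrary, \eqref{regular} holds.
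\end{proof}

\section{Convergence of $u^\epsilon$}\label{sec:conv}
\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Let $f$ and $c_f$ be as in Theorem \ref{speeds}. Put $\overline H(p):=|p|c_f(p/|p|)$ and $\overline H(0):=0$, so that $\overline H$ is Lipschitz. Let $u^*$ and $u_*$ be the upper and lower half-relaxed limits of $u^\epsilon$ on $\R^n\times[0,\infty)$, and define
$$\tau_-(x):=\inf\{t\ge0:u^*(x,t)\ge\theta\},\qquad\tau_+(x):=\inf\{t>0:u_*(x,t)=1\}.$$

By \eqref{spread}, we have $u_*=1$ in the open cone $\{|x'-x|<c_0(t'-t)\}$ whenever $u^\epsilon(\cdot,t)\ge\alpha$ on balls $B(x_\epsilon,\epsilon R_\alpha)$ with $x_\epsilon\to x$. This applies if $u_*(x,t)=1$, and also if $t=0$ and $x\in G_0$. Hence $\tau_+$ is Lipschitz and vanishes on $G_0$, and $u^\epsilon\to1$ locally uniformly in $\{t>\tau_+(x)\}$. In particular $\tau_-\le\tau_+$.

Since $u^*$ is upper semicontinuous, $\tau_-$ is lower semicontinuous and $u^*(x,\tau_-(x))\ge\theta$. Comparing with the constant solution $\theta/2$ by Lemma \ref{local}, we see that $\tau_->0$ outside $G_0$. If $t<\tau_-(x)$, then $x\notin G_0$, and $u^\epsilon<\theta$ for small $\epsilon$ on a cylinder $B(x,r)\times[0,t']$ with $t'>t$. There $u^\epsilon_t=\epsilon\Delta u^\epsilon$, and after decreasing $r$ the initial data tend to $0$ uniformly. The barriers $o(1)+4r^{-2}(|y-x'|^2+2n\epsilon t)$, with $x'\in B(x,r/2)$, show that $u^\epsilon\to0$ uniformly on $B(x,r/2)\times[0,t']$. Thus $u^\epsilon\to0$ locally uniformly in $\{t<\tau_-(x)\}$. It remains to prove that $\tau_-$ and $\tau_+$ coincide and solve \eqref{eff}.

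We first show that $\tau_-$ is a supersolution. Let a smooth function with gradient $p$ at $x_0\notin G_0$ touch $\tau_-$ from below at $x_0$. Put $t_0:=\tau_-(x_0)>0$, and suppose that $\overline H(p)<1$. Fix $\kappa>0$ with $\overline H(p)<1-2\kappa$. For small $h\in(0,t_0)$ we have $\tau_-(x)\ge t_0+p\cdot(x-x_0)-\kappa h$ on the closed ball $\mathcal B$ of center $x_0$ and radius $3Mh$. Hence
$$u^\epsilon(\cdot,t_0-h)\to0\quad\text{uniformly on }\mathcal B\cap\{p\cdot(x-x_0)\ge-(1-2\kappa)h\}.$$
If $p=0$, this set is all of $\mathcal B$, and Lemma \ref{local} gives $u^*(x_0,t_0)\le\theta/2$. If $p\ne0$, put $e:=p/|p|$, choose $c$ with $c_f(e)<c<(1-2\kappa)/|p|$, and take $\delta<\theta$ as in \eqref{up}. Let $z:=\epsilon^{-1}(x_0-(1-2\kappa)he/|p|)$. Lemma \ref{local} with $T=2h/\epsilon$ gives, for small $\epsilon$,
$$u^\epsilon(x,t)\le V^\delta_z\Big(\frac x\epsilon,\frac{t-t_0+h}\epsilon\Big)+2n\exp(-2h/\epsilon)\quad\text{if }|x-x_0|\le Mh,\ |t-t_0|\le h.$$
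In a fixed neighborhood of $(x_0,t_0)$ we have $(x/\epsilon-z)\cdot e\ge c(t-t_0+h)/\epsilon$, so \eqref{up} yields $u^*(x_0,t_0)\le\delta$. In both cases this contradicts $u^*(x_0,t_0)\ge\theta$.

Next we show that $\tau_+$ is a subsolution. Let a smooth function with gradient $p$ at $x_0\notin G_0$ touch $\tau_+$ from above at $x_0$. Put $t_0:=\tau_+(x_0)>0$, and suppose that $\overline H(p)>1$. With $e:=p/|p|$, choose $c<c_f(e)$ and $\kappa\in(0,1)$ such that $(1-\kappa)c|p|>1+2\kappa$. For small $h$ we have $\tau_+(x)\le t_0+p\cdot(x-x_0)+\kappa h$ on $\mathcal B$, so
$$u^\epsilon(\cdot,t_0-h)\to1\quad\text{uniformly on }\mathcal B\cap\{p\cdot(x-x_0)\le-(1+2\kappa)h\}.$$
Let $z:=\epsilon^{-1}(x_0-(1+2\kappa)he/|p|)$. By Lemma \ref{local},
$$u^\epsilon(x,t_0-\kappa h)\ge U^\alpha_z\Big(\frac x\epsilon,\frac{(1-\kappa)h}\epsilon\Big)-2n\exp(-2h/\epsilon)\quad\text{if }|x-x_0|\le Mh .$$
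By \eqref{low}, the right side tends to $1$ uniformly for $x$ near $x_0$. Hence $\tau_+(x_0)\le t_0-\kappa h$, a contradiction.

Finally, $w_\pm:=1-\exp(-\tau_\pm)$ are bounded and vanish on $G_0$. By the homogeneity of $\overline H$, they are respectively a subsolution and a supersolution of $w+\overline H(Dw)=1$ in $\R^n\setminus G_0$. The usual comparison argument \cite{CIL} applies. Suppose that $b:=\sup(w_+-w_-)>0$, and maximize
$$w_+(x)-w_-(y)-\lambda^{-1}|x-y|^2-\beta(1+|x|^2)^{1/2}.$$
For small $\beta$ and then small $\lambda$, the maximum is attained at points $x,y\notin G_0$ with $w_+(x)-w_-(y)\ge b/2$. The viscosity inequalities bound this difference by $\beta\operatorname{Lip}(\overline H)$, which is impossible for small $\beta$. Therefore $\tau_+=\tau_-$ solves \eqref{eff}. The same comparison shows that it is the only continuous nonnegative solution.
\end{proof}

\section{Failure of Homogenization for $n\ge4$}\label{sec:fail}
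We now prove Theorem \ref{main3}. The medium consists of a slowly burning background and sparse parallel chains of small hot spots. Each chain burns quickly until it reaches a gate, which is a spot whose ignition temperature is slightly too high. In certain thick slabs we open some of the gates by a very small change of $f$, and the front then crosses these slabs at the speed of the chains.

Let $n\ge4$, write $x=(x_1,y)$ with $y\in\R^{n-1}$, and let $e^{s\Delta}$ denote the heat semigroup. Fix $r\in(0,\frac14]$ with $(1+r)^{2-n}\ge\frac12$. Let $\chi$ be smooth and radial, positive in $B(0,r)$ and zero elsewhere. Put
$$G_T:=\int_0^Te^{s\Delta}\chi\,ds,\qquad G:=G_\infty,\qquad W(x):=\sum_{m\ge1}G(x+me_1)\quad\text{for }|x|\le r,$$
and normalize $\chi$ so that $G(x)=|x|^{2-n}$ for $|x|\ge r$. On $\overline B(0,r)$ we have $G\ge r^{2-n}\ge16$ and $W\ge G(\cdot+e_1)\ge\frac12$, and $G_T\uparrow G$ locally uniformly. Let $\tilde\chi(y):=\|\chi\|_\infty\one_{\{|y|\le r\}}$, so that $\sum_{m\in\Z}\chi(x-me_1)\le\tilde\chi(y)$. Since $n-1\ge3$, there is $C_*\ge1$ with
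\begin{equation}\label{line}
\int_0^\infty(e^{s\Delta}\tilde\chi)(y)\,ds\le C_*(1+|y|)^{3-n}.
\end{equation}
In particular $W\le C_*$, and $W$ is smooth. Put $q:=1/(32C_*)$ and $\Lambda(a):=\min\{1,a_+\}$.

The \emph{sites} are the points $\sigma=(m,j)$ with $m\in\Z$ and $j$ in a lattice $\mathcal L_1\subset\Z^{n-1}$. The sites with a given $j$ form a \emph{chain}. Each site has a \emph{margin} $\eta(\sigma)\in[-\frac14,\frac14]$. For a constant $v>0$, we set
\begin{equation}\label{example}
\begin{split}
f(x,u):={}&\frac{v^2}{16}\Big(u-\frac12\Big)_+(1-u)_+\\
&+q\min\{1,2(1-u)_+\}\sum_\sigma\chi(x-\sigma)\,\Lambda\Big(\frac uq-W(x-\sigma)+\eta(\sigma)\Big).
\end{split}
\end{equation}
The factors $\Lambda$ vanish for $u\le q/4$ and equal $1$ for $u\ge\frac12$. So $f$ is Lipschitz and satisfies \eqref{A1} and \eqref{A2} with $\theta=q/4$ and $\theta_0=\frac12$. It satisfies \eqref{A4} because it is nondecreasing in $u$ on $[0,\frac12]$.

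Given a solution $u$, we say that $\sigma$ is \emph{lit from time $t$} if its factor $\Lambda$ equals $1$ on $B(\sigma,r)\times[t,\infty)$.

\begin{lemma}\label{domino}
For each $\eta\in(0,\frac14]$ there are $J(\eta)\in\mathbb N$ and $T(\eta)>0$, depending only on $\eta,n,\chi$, with the following property. If $\eta(\sigma)\ge\eta$ and the sites $\sigma-ie_1$, $1\le i\le J(\eta)$, are lit from time $t$, then $\sigma$ is lit from time $t+T(\eta)$.
\end{lemma}
\begin{proof}
Suppose that for times $s\ge t$ a function $h\ge0$ is bounded by the part of the sum in \eqref{example} that comes from the chain of $\sigma$, evaluated at $u$. By \eqref{line}, the function $\underline u(s):=q\int_t^se^{(s-s')\Delta}h(s')\,ds'$ is at most $qC_*\le\frac12$. So $f(x,u)\ge qh$ wherever $u<\underline u$, and the maximum principle gives $u\ge\underline u$.

Choose $J$ and $T'$ so that $\sum_{i=1}^JG_{T'}(\cdot+ie_1)\ge W-\eta/2$ and $G_{T'}\ge2$ on $B(0,r)$. Let $a:=u/q-W(\cdot-\sigma)+\eta(\sigma)$. Taking $h=\sum_{i=1}^J\chi(\cdot-\sigma+ie_1)$, we get $a\ge\eta/2$ on $B(\sigma,r)$ from time $t+T'$ on. Suppose that $a\ge b$ on $B(\sigma,r)$ from a time $t'\ge t$ on, where $0<b\le1$. Then we may add $b\chi(\cdot-\sigma)\one_{\{s\ge t'\}}$ to $h$, and we get $a\ge2b$ from time $t'+T'$ on. After a number of doublings that depends only on $\eta$, we have $a\ge1$.
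\end{proof}

We now choose the parameters. For $k\ge0$ put
$$\eta_k:=2^{-k-2},\qquad T_k:=T(\eta_k),\qquad J_k:=\max_{i\le k}J(\eta_i),\qquad v:=\frac1{40(T_0+1)} .$$
Starting from $N_0=L_0=P_0=1$, we choose positive integers $N_k,C_k,L_k,S_k,P_k$ for $k\ge1$, in this order.
\begin{enumerate}
\item[(a)] $N_k$ is a multiple of $N_{k-1}$, and $N_k\ge2^kT_k$.
\item[(b)] $C_k\ge\max\{2/v,P_{k-1}\}$, and with the notation $A_i:=C_i+N_i$,
$$q^{-1}\exp\big(-v(C_k-1)/2\big)+\sum_{1\le i<k}\exp\big(-(C_k-1)/A_i\big)\le\eta_k/2 .$$
\item[(c)] Let $\Gamma_k:=\int_0^\infty\exp(-vs/(2A_k))\,e^{s\Delta}\tilde\chi\,ds$, which decays exponentially in $y$. We take $L_k$ to be a multiple of $3L_{k-1}$ so large that
$$C_*(L_k/2)^{3-n}\le\frac{\eta_k}{40},\qquad\sup_y\sum_{j\in L_k\Z^{n-1},\ |y-j|\ge L_k/2}\Gamma_k(y-j)\le\frac{\eta_k}{40}.$$
\item[(d)] Let $\rho_k,T_{*,k}$ be given by Lemma \ref{collective} for the radii $r/2$ and $nL_k$, with $\gamma=q\min_{\overline B(0,r/2)}\chi$, $\alpha=1-\frac1{2k}$, and $\alpha'=1$. We take $S_k\ge2A_k$ so large that
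$$t_k:=\frac{S_k}{40v}\ge k(A_k+L_k+J_k+\rho_k+T_{*,k}).$$
\item[(e)] $P_k\ge2^{k+2}S_k$.
\end{enumerate}

Fix a coordinate vector $e'$ of $\R^{n-1}$, and let $\mathcal L_k:=(L_1+\dots+L_{k-1})e'+L_k\Z^{n-1}$. These sets decrease. Their intersection is empty, since their distance from the origin tends to infinity. We say that the chain $j$ has \emph{level} $k$ if $j\in\mathcal L_k\setminus\mathcal L_{k+1}$. Let $\nu(m):=\sup\{i:N_i\text{ divides }m\}$ and $I_k:=[2A_k,S_k]+P_k\Z$. On a chain of level $k$ we set
$$\eta(m,j):=\begin{cases}\eta_{\nu(m)}&\text{if }\nu(m)<k,\\ \eta_k&\text{if }\nu(m)\ge k\text{ and }m\in I_k,\\ -\eta_k&\text{if }\nu(m)\ge k\text{ and }m\notin I_k.\end{cases}$$
The sites of the last kind are the \emph{gates}. If we replace by $0$ all margins of absolute value at most $\eta_k$, the margins become periodic, with period $N_kP_1\cdots P_{k-1}$ in $m$ and periods $L_k\Z^{n-1}$ in $j$. This changes $f$ by at most $q\|\chi\|_\infty\eta_k$. Hence $f$ is a uniform limit of periodic nonlinearities, and \eqref{A3} holds.

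To bound the solution from above, we use a planar barrier that moves with speed $v$ and jumps over the slabs. Define
$$F:=\bigcup_{k\ge1}\big((A_k,S_k)+P_k\Z\big),\qquad X(t):=\max\{\xi\ge0:|[0,\xi]\setminus F|\le vt\}.$$
Only the terms with index $i<k$ meet $[0,A_k]$. By (b) and (e), each of them has measure at most $2S_iA_k/P_i\le2^{-i-1}A_k$ in that interval. So $|[0,A_k]\setminus F|\ge A_k/2$. It follows that $X$ is finite and that
\begin{equation}\label{slowtimes}
X(t_k')\le4vt_k'\quad\text{for }t_k':=A_k/(4v).
\end{equation}
The function $X$ is piecewise linear with slope $v$ and has locally finitely many jumps, all upward. Since $F$ is open, $X(t)\notin F$.

\begin{proposition}\label{barrier}
If $u(\cdot,0)\le\one_{\{x_1\le0\}}$, then $u(x,t)\le\exp(-v(x_1-X(t))/2)+\frac18$ for $x_1\ge X(t)$.
\end{proposition}
\begin{proof}
Let $Y_k(t)$ be the least multiple of $N_k$ that is at least $X(t)+C_k$. It is nondecreasing in $t$, and $Y_k(t)<X(t)+A_k$. Since $X(t)\notin F$, we have $Y_k(t)\notin I_k$. So $(Y_k(t),j)$ is a gate on every chain $j$ of level $k$. For such a chain, put
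$$h_j(x,s):=\sum_{m<Y_k(s)}\chi(x-(m,j)),\qquad w_j(\cdot,t):=\int_0^te^{(t-s)\Delta}h_j(\cdot,s)\,ds .$$
We will show that
$$\bar u:=\Phi+q\sum_jw_j,\qquad\Phi:=\exp\big(-v(x_1-X(t))/2\big),$$
is a supersolution. The sum is at most $t\|\chi\|_\infty$, so $\bar u$ is finite.

We first estimate the heat produced by the chains. If $j$ has level $k$, then $h_j(\cdot,s)$ is supported in $\{x_1\le X(s)+A_k\}$, so
$$h_j(x,s)\le3\exp\big(-(x_1-X(s))/A_k\big)\tilde\chi(y-j).$$
The semigroup $e^{(t-s)\Delta}$ multiplies the exponential factor by $\exp((t-s)/A_k^2)$. Since $X(s)\le X(t)-v(t-s)$ and $1/A_k\le v/2$, we obtain
\begin{equation}\label{chainheat}
w_j(x,t)\le3\exp\big(-(x_1-X(t))/A_k\big)\,\Gamma_k(y-j).
\end{equation}
Fix $y$, and call a chain $j$ of level $i$ \emph{near} if $|y-j|<L_i/2$. By (c), the chains of level $i$ that are not near contribute at most $\eta_i/40$ to $\sum_j\Gamma_i(y-j)$. Each level has at most one near chain. List the near chains as $j_1,j_2,\dots$, with levels $i_1<i_2<\cdots$. Then $j_l$ and $j_{l+1}$ are distinct points of $\mathcal L_{i_l}$, so $|y-j_{l+1}|\ge L_{i_l}/2$. By \eqref{line} and (c),
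\begin{equation}\label{near}
\Gamma_{i_1}(y-j_1)\le C_*,\qquad\Gamma_{i_{l+1}}(y-j_{l+1})\le\eta_{i_l}/40\quad\text{for }l\ge1 .
\end{equation}
Consequently
\begin{equation}\label{total}
q\sum_jw_j\le3q\Big(C_*+\frac2{40}\sum_{i\ge1}\eta_i\Big)\le\frac18\quad\text{for }x_1\ge X(t).
\end{equation}

Next we check that the barrier does not ignite a gate or any site beyond it. Let $\sigma=(m,j)$ lie on a chain of level $k$, with $m\ge Y_k(t)$, and let $x\in B(\sigma,r)$. Then $x_1-X(t)\ge C_k-1$. Moreover $j_1=j$, because a chain of level $i<k$ is at distance at least $L_i-r\ge L_i/2$ from $y$. By \eqref{chainheat}, (c), and \eqref{near}, the other chains of level at least $k$ contribute at most $\frac6{40}\sum_{i\ge k}\eta_i\le\eta_k/2$ to $\bar u/q$. The chains of level $i<k$ contribute at most $\exp(-(C_k-1)/A_i)$. By (b), these terms and $\Phi/q$ add up to at most $\eta_k/2$. Since $Y_k$ is nondecreasing, we conclude that
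$$\frac{\bar u(x,t)}q\le\eta_k+w_j(x,t)\le\eta_k+\sum_{m'<Y_k(t)}G(x-(m',j)).$$
If $m=Y_k(t)$, the last sum equals $W(x-\sigma)$, and $\eta(\sigma)=-\eta_k$. If $m>Y_k(t)$, the sum is at most $W(x-\sigma)-\frac12$, and $\eta_k+\eta(\sigma)\le\frac12$. In both cases the factor $\Lambda$ of $\sigma$ vanishes at $\bar u(x,t)$. Thus the second term of \eqref{example}, evaluated at $\bar u$, is at most $q\sum_jh_j$.

The first term of \eqref{example} vanishes unless $\frac12<\bar u<1$. In that case $x_1>X(t)$, so $\Phi\ge\frac14$ by \eqref{total}, and the term is at most $v^2/16\le v^2\Phi/4$. Between the jumps of $X$ we have $\Phi_t-\Delta\Phi=v^2\Phi/4$, and therefore $\bar u_t-\Delta\bar u\ge f(x,\bar u)$. At the jumps $\bar u$ increases. Since $\bar u(\cdot,0)\ge\one_{\{x_1\le0\}}$, comparison gives $u\le\bar u$, and \eqref{total} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
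Let $c_0$ be the constant in \eqref{spread} for the first term of \eqref{example}. Put $c:=c_0/2$ and
$$Q:=\{5v\le x_1\le9v,\ |y|\le c/8\}.$$
By Proposition \ref{barrier} and \eqref{slowtimes}, we have $u(t_k'x,t_k')\le\exp(-v^2t_k'/2)+\frac18$ on $Q$. This proves the upper bound.

For the lower bound, note that $u$ tends to $1$ locally uniformly. So by \eqref{spread}, $u(x,t)\ge\frac12$ for $|x|\le ct$ and all large $t$. Let $k$ be large, and consider a chain $j$ of level $k$ with $|j|\le ct_k/4$. By (d), the balls around its sites with $2A_k-J_k\le m<2A_k$ lie in $B(0,ct_k/2)$. These sites are therefore lit from time $t_k/2$.

The sites with $2A_k\le m\le10vt_k=S_k/4$ have $m\in I_k$, so their margins are $\eta_{\min\{\nu(m),k\}}>0$. By Lemma \ref{domino} they are lit one after another. At most $10vt_k/N_i$ of them have margin $\eta_i$, so by (a) this takes a total time of at most
$$10vt_k\sum_{i=0}^k\frac{T_i}{N_i}\le10vt_k(T_0+1)=\frac{t_k}4 .$$
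Let $E$ be the union of the balls of radius $r/2$ around all these sites, over all the chains considered. With $\gamma$ as in (d), we have
$$u_t-\Delta u\ge\gamma\one_E(1-u)\quad\text{for }t\ge3t_k/4 .$$
Two points of $\mathcal L_k$ that differ by $L_ke'$ cannot both lie in $\mathcal L_{k+1}$. So every point of $\R^n$ is within distance $nL_k$ of a site on a chain of level $k$. By (d), for large $k$ and $x\in t_kQ$, the ball $B(x,\rho_k+nL_k)$ lies in $\{2A_k\le x_1\le10vt_k,\ |y|\le ct_k/4\}$, and $T_{*,k}\le t_k/4$. Lemma \ref{collective}, applied on the time interval $[t_k-T_{*,k},t_k]$, gives $u(x,t_k)\ge1-\frac1{2k}$. This proves the lower bound.

Finally, the datum $\one_{\{x_1\le0\}}$ is invariant under the scaling and satisfies \eqref{data} with $G_0=\{x_1\le0\}$. If $f$ homogenized, $\tau$ would be a positive multiple of $(x_1)_+$. Then $u(tx,t)$ would converge as $t\to\infty$ for every $x\in Q$ outside one hyperplane, contrary to the two bounds.
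\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} D. G. Aronson and H. F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \emph{Adv. Math.}, 30:33--76, 1978.
\bibitem{BS} G. Barles and P. E. Souganidis. A new approach to front propagation problems: theory and applications. \emph{Arch. Ration. Mech. Anal.}, 141:237--296, 1998.
\bibitem{BH} H. Berestycki and F. Hamel. Front propagation in periodic excitable media. \emph{Comm. Pure Appl. Math.}, 55:949--1032, 2002.
\bibitem{BN} H. Berestycki and G. Nadin. Asymptotic spreading for general heterogeneous Fisher-KPP type equations. \emph{Mem. Amer. Math. Soc.}, 280(1381), 2022.
\bibitem{CIL} M. G. Crandall, H. Ishii, and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.
\bibitem{ES} L. C. Evans and P. E. Souganidis. A PDE approach to geometric optics for certain semilinear parabolic equations. \emph{Indiana Univ. Math. J.}, 38:141--172, 1989.
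\bibitem{GF} J. G\"artner and M. I. Freidlin. On the propagation of concentration waves in periodic and random media. \emph{Soviet Math. Dokl.}, 20:1282--1286, 1979.
\bibitem{GHR} H. Guo, F. Hamel, and L. Rossi. Reaction-diffusion equations in periodic media: spreading speeds and spreading sets. arXiv:2609.18795, 2026.
\bibitem{I} H. Ishii. Almost periodic homogenization of Hamilton-Jacobi equations. In \emph{International Conference on Differential Equations (Berlin, 1999)}, pages 600--605. World Scientific, 2000.
\bibitem{LZ} J. Lin and A. Zlato\v s. Stochastic homogenization for reaction-diffusion equations. \emph{Arch. Ration. Mech. Anal.}, 232:813--871, 2019.
\bibitem{NR} J. Nolen and L. Ryzhik. Traveling waves in a one-dimensional heterogeneous medium. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1021--1047, 2009.
\bibitem{R} L. Rossi. The Freidlin-G\"artner formula for general reaction terms. \emph{Adv. Math.}, 317:267--298, 2017.
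\bibitem{W} H. F. Weinberger. On spreading speeds and traveling waves for growth and migration models in a periodic habitat. \emph{J. Math. Biol.}, 45:511--548, 2002.
\bibitem{Xin} J. Xin. Existence of planar flame fronts in convective-diffusive periodic media. \emph{Arch. Ration. Mech. Anal.}, 121:205--233, 1992.
\bibitem{Zhang} Y. Zhang. Asymptotic behavior of a nonlocal KPP equation with an almost periodic nonlinearity. arXiv preprint, 2014.
\bibitem{ZZ} Y. P. Zhang and A. Zlato\v s. Long time dynamics for combustion in random media. \emph{Arch. Ration. Mech. Anal.}, 243:33--94, 2022.
\bibitem{Z13} A. Zlato\v s. Generalized traveling waves in disordered media: existence, uniqueness, and stability. \emph{Arch. Ration. Mech. Anal.}, 208:447--480, 2013.
\bibitem{Z17} A. Zlato\v s. Propagation of reactions in inhomogeneous media. \emph{Comm. Pure Appl. Math.}, 70:884--949, 2017. arXiv:1401.1175.
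\end{thebibliography}
\end{document}
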